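\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{example}{Example}
\newtheorem{algo}{Algorithm}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fqm}{\mathbb F_{q^m}}
\newcommand{\LL}{\mathbb L}
\newcommand{\g}{\mathbf g}
\newcommand{\rr}{\mathbf r}
\newcommand{\cc}{\mathbf c}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\uu}{\mathbf u}
\newcommand{\B}{\mathbf B}
\newcommand{\C}{\mathbf C}
\newcommand{\Gab}{\mathsf{Gab}}
\newcommand{\IGab}{\mathsf{IGab}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\qvan}{qvan}
\DeclareMathOperator{\Tr}{Tr}

\title{List Decoding of Interleaved Gabidulin Codes up to Capacity\\ with Explicit Evaluation Points}
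\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Evaluation points are constructed for which interleaved Gabidulin codes can be list decoded up to capacity in polynomial time. The construction is deterministic and works over every base field $\Fq$. For length $n$, dimension $k$ and any interleaving order, including order one, the decoder corrects $n-k-\varepsilon n$ rank errors and returns at most $\lceil 2/\varepsilon\rceil$ codewords. The extension degree is $O(n/\varepsilon^6)$. With an extension degree quadratic in $n$, the radius for any fixed list size is within an additive constant of the generalized Singleton bound. The decoder has three steps: the received word is interpolated together with some of its Galois conjugates, a linear system is solved, and the list is read off from a simultaneous eigenvalue problem. We also bound the failure probability of the resulting unique decoder and include row and column erasures.
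\end{abstract}

\section{Introduction}

Rank-metric codes are a basic tool for error control in random linear network coding \cite{SKK08}. The best known among them are the Gabidulin codes \cite{Del78,Gab85,Rot91}, whose codewords are evaluations of linearized polynomials over $\Fqm$. Stacking $s$ such codewords gives an \emph{interleaved} Gabidulin code.

Wachter-Zeh and Zeh \cite{WZ14} found an interpolation-based list decoder for these codes. For length $n$ and elementary dimension $k$, it reaches every radius $\tau<s(n-k+1)/(s+1)$. In polynomial time, however, it produces only an affine space containing the list, and this space may have $q^{m(s-1)k}$ elements. For $s=1$ its radius is half the minimum distance. To our knowledge, no family of Gabidulin codes of constant rate has been known to have a polynomial-time list decoder beyond half the minimum distance. The existence of such a family is the algorithmic part of Open Problem~1.1 in \cite{GXYZ24}.

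In this paper, that problem is solved. Let $q$ be any prime power, let $h\ge1$, and let $\delta\le n$ be a positive multiple of four. We construct evaluation points in a field $\Fqm$ with $m=O(h^4n^2/\delta)$. For every interleaving order, every $k$ and every $\ell\le h$, a ball of radius
\begin{equation}\label{eq:radius}
\tau<\frac{\ell}{\ell+1}\Big(n-k+1-\frac{\ell-1}{2}\,\delta\Big)
\end{equation}
then contains at most $\ell$ codewords, and all of them are found in polynomial time (Theorem~\ref{thm:list}). Thus the factor $s/(s+1)$ of \cite{WZ14} is replaced by $\ell/(\ell+1)$, where $\ell$ can be chosen freely. Taking $\delta$ proportional to $n$ gives the radius $n-k-\varepsilon n$ with $m=O(n/\varepsilon^6)$. Taking $\delta=4$ gives a radius within $2\ell$ of the generalized Singleton bound. A restriction on the evaluation points cannot be avoided (see Section~\ref{sec:known}).

Our evaluation points are chosen such that a field automorphism acts on them like a linearized polynomial of degree at most $\delta$. The conjugates of one received word therefore form a received word of an interleaved code, to which the interpolation of \cite{WZ14} applies. The main work is to ensure that only few messages satisfy the resulting equation.

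Section~\ref{sec:prelim} fixes the notation and reviews earlier results. Section~\ref{sec:principle} states the property that we need from the evaluation points and derives the three decoding steps from it. Section~\ref{sec:construction} constructs such points. List decoding and unique decoding are treated in Section~\ref{sec:decoding}, and erasures in Section~\ref{sec:erasures}. Section~\ref{sec:conclusion} describes what remains open.

\section{Preliminaries and Known Approaches}\label{sec:prelim}

\subsection{Definitions and Notations}

Let $q$ be a power of the prime $p$, let $K=\Fqm$, and write $[i]=q^i$. By \emph{polynomial time} we mean deterministic time polynomial in $p$, $\log q$, $m$ and $s$. The dependence on $p$ comes only from standard subroutines, such as finding roots of polynomials \cite{Ber70}.

We write the ring $\LL$ of linearized polynomials over $K$ in skew notation. Its elements are $f=\sum_i f_iX^i$, where $X\alpha=\alpha^qX$ for $\alpha\in K$, and $f$ acts on $K$ by $f(v)=\sum_if_iv^{[i]}$. Multiplication is composition, and $\deg f$ is the $q$-degree. Polynomials are never reduced modulo $X^m-1$. The degree of a vector over $\LL$ is the largest degree of an entry. For an automorphism $\psi$ of $K$, the polynomial $f^\psi$ is obtained by applying $\psi$ to the coefficients; the same notation is used for ordinary polynomials and rational functions. Maps are applied to vectors entry by entry.

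We use the following standard facts \cite{LN97}. The ring $\LL$ has no zero divisors. The roots of $f\ne0$ form an $\Fq$-space of dimension at most $\deg f$. Every $\Fq$-subspace $W\subseteq K$ is the root space of a monic \emph{subspace polynomial} $G$ of degree $\dim W$, and $f$ vanishes on $W$ if and only if $f\in\LL G$. If $g_0,\dots,g_{n-1}\in K$ are linearly independent over $\Fq$, then the matrix $\qvan_\kappa(\g)=(g_j^{[i]})_{0\le i<\kappa,\,0\le j<n}$ has rank $\min\{\kappa,n\}$.

A fixed basis of $K$ over $\Fq$ identifies $\rr\in K^{s\times n}$ with a matrix in $\Fq^{sm\times n}$. Its rank is denoted by $\rk\rr$ and its right kernel by $\ker\rr\subseteq\Fq^n$. Kernel vectors are columns.

\subsection{(Interleaved) Gabidulin Codes}

\begin{definition}[Interleaved Gabidulin Code]
Let the entries of $\g=(g_0\ \dots\ g_{n-1})\in K^n$ be linearly independent over $\Fq$, and let $1\le k^{(1)},\dots,k^{(s)}\le n$. The code $\IGab[s;n,k^{(1)},\dots,k^{(s)}]$ consists of all matrices in $K^{s\times n}$ whose $i$-th row is $f^{(i)}(\g)$ for some $f^{(i)}\in\LL$ with $\deg f^{(i)}<k^{(i)}$. For $s=1$ we write $\Gab[n,k]$.
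\end{definition}

Throughout, $k=\max_ik^{(i)}$, and $d=n-k+1$ is the minimum rank distance. Condition \eqref{eq:radius} is equivalent to
\begin{equation}\label{eq:radius2}
(\ell+1)\,\tau<\ell d-\delta\binom{\ell}{2}.
\end{equation}

\subsection{Known Approaches for Decoding Beyond Half the Minimum Distance}\label{sec:known}

\subsubsection*{Interleaved Codes}
The decoders of \cite{LO06,SB10} correct random errors of rank up to $s(n-k)/(s+1)$ when all $k^{(i)}$ are equal. Theorem~2 of \cite{WZ14} handles arbitrary errors of rank $\tau<(sn-\sum_ik^{(i)}+s)/(s+1)$ and computes, in $O(s^3n^2)$ field operations, an affine space that contains the list. The algorithms of \cite{BJPR21} are faster and have the same radius.

\subsubsection*{Bounds on the List Size}
Some families of Gabidulin codes have exponentially large lists just one step beyond half the minimum distance \cite{RW16}. Adding zero rows shows the same for their interleaved versions. Hence no result like ours holds for all $\g$. For any $\g$, list size $\ell$ limits the radius to the \emph{generalized Singleton bound} $\ell(n-k)/(\ell+1)$, see \cite{ST20} and \cite[Lemma~1.2]{GXYZ24}.

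Guo, Xing, Yuan and Zhang \cite{GXYZ24,GXYZ25} proved that \emph{random} evaluation points attain this bound with $m=O_\ell(n^2)$, and approach it with $m$ linear in $n$. In their corrected form, these results assume $q\ge n-k-1$. Yuan and Zhu \cite{YZ26} showed for every $q$ that random evaluation points give the radius $n-k-\varepsilon n$ with list size $O(1/\varepsilon)$ and $m=O(n/\varepsilon^2)$. These works provide neither explicit points nor a decoder.

\subsubsection*{Subcodes}
Guruswami and Xing \cite{GX13} take the evaluation points from a subfield and interpolate the conjugates of the received word. The solution space is exponentially large, so they pass to a subcode. Guruswami, Wang and Xing \cite{GWX16} made this explicit and obtained $\Fq$-linear subcodes that are decodable up to $n-k-\varepsilon n$ with list size $q^{\mathrm{poly}(1/\varepsilon)}$. We take the use of conjugates from \cite{GX13}, but decode the entire code.

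\section{Principle of Decoding by Virtual Interleaving}\label{sec:principle}

In this section $s=1$. We create an interleaved word from a single received word, as is done for Reed--Solomon codes in \cite{SSB10}.

\subsection{Twistable Evaluation Points}

\begin{definition}[Twistable Vector]\label{def:twist}
Let $1\le h\le m$ and $\delta\ge1$. A vector $\g\in K^n$ with $\Fq$-linearly independent entries is \emph{$(h,\delta)$-twistable} if there are an automorphism $\psi$ of $K$ over $\Fq$ and $P\in\LL$ with $\deg P\le\delta$ such that the following holds, where $\Phi(f)=f^\psi P$.
\begin{itemize}
\item[(T1)] $\psi(\g)=P(\g)$.
\item[(T2)] Let $1\le\nu\le h$, and let $f_1,\dots,f_\nu\in\LL$ be linearly independent over $\Fq$ and of degree less than $n-(\nu-1)\delta$. Put $\ff=(f_1,\dots,f_\nu)$. Then $\ff,\Phi(\ff),\dots,\Phi^{\nu-1}(\ff)$ are left linearly independent over $\LL$.
\end{itemize}
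\end{definition}

The map $\Phi$ is $\Fq$-linear, and (T1) gives
\begin{equation}\label{eq:conj}
\psi^i\big(f(\g)\big)=\Phi^i(f)(\g),\qquad \deg\Phi^i(f)\le\deg f+i\delta .
\end{equation}
Points in a subfield satisfy (T1) with $P=1$, but they violate (T2). Condition (T2) plays the role that the folded Wronskian criterion \cite{GK16} plays for folded Reed--Solomon codes. For the rest of this section, $\g$ is $(h,\delta)$-twistable, and $\psi$ and $P$ are known to the decoder.

\begin{lemma}[Joint Kernel of Codewords]\label{lem:kernel}
Let $1\le\nu\le h$, and let $f_1,\dots,f_\nu\in\LL$ be linearly independent over $\Fq$ and of degree less than $k$. Let $\C_j\in\Fq^{m\times n}$ be the matrix of $f_j(\g)$, and put $\kappa=k-1+(\nu-1)\delta$.
\begin{itemize}
\item[(a)] The right kernel of $(\C_1\ \dots\ \C_\nu)$ has dimension at most $\nu(k-1)+\delta\binom{\nu}{2}$.
\item[(b)] Let $\kappa<n$, and let the columns of $\B\in K^{n\times(n-\kappa)}$ be a basis of the right kernel of $\qvan_\kappa(\g)$. Then $(\C_1\B\ \dots\ \C_\nu\B)$ has full column rank over $K$.
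\end{itemize}
\end{lemma}

\begin{proof}
If $\kappa\ge n$, then appending $\C_\nu$ increases the dimension of the kernel by at most $n\le\kappa$, and (a) follows by induction on $\nu$. So let $\kappa<n$.

Let $\mathcal M\subseteq\LL^\nu$ be the left module generated by $\Phi^i(\ff)$, $0\le i<\nu$. By (T2), these vectors are a basis. Among all bases $\mathbf m_1,\dots,\mathbf m_\nu$ of $\mathcal M$ whose degrees $d_i$ are at most $\kappa$, choose one with the smallest sum of degrees. By \eqref{eq:conj},
\[
\textstyle\sum_i d_i\le\nu(k-1)+\delta\binom\nu2 .
\]
The leading coefficient vectors of the $X^{\kappa-d_i}\mathbf m_i$ are linearly independent over $K$. Indeed, given a relation, let $i_0$ be an index of largest degree that occurs in it. Applying an inverse Frobenius power to the relation gives $\alpha_i\in K$ with $\alpha_{i_0}\neq0$ such that $\sum_i\alpha_iX^{d_{i_0}-d_i}\mathbf m_i$ has degree less than $d_{i_0}$. This vector could replace $\mathbf m_{i_0}$, contrary to minimality.

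Multiplication by $X$ preserves the independence of leading coefficient vectors. Hence every vector of $\LL^\nu$ is congruent modulo $\mathcal M$ to a vector of degree less than $\kappa$. Moreover, $\mathcal M$ contains the $\sum_i(\kappa-d_i)$ independent vectors $X^l\mathbf m_i$, $0\le l<\kappa-d_i$, all of degree less than $\kappa$. Therefore $\dim_K\LL^\nu/\mathcal M\le\sum_id_i$.

Now let $\uu=(\uu_1,\dots,\uu_\nu)$ with $\uu_j\in K^n$ and $\sum_j\C_j\uu_j=\mathbf 0$. Define a $K$-linear form on $\LL^\nu$ by
\[
\Theta_\uu(y_1,\dots,y_\nu)=\textstyle\sum_jy_j(\g)\,\uu_j .
\]
The linear map $\uu\mapsto\Theta_\uu$ is injective since $\qvan_n(\g)$ is invertible. Let $\boldsymbol\gamma\in K^m$ be the fixed basis. For every automorphism $\phi$ of $K$ over $\Fq$ we have $\phi(f_j(\g))=\phi(\boldsymbol\gamma)\C_j$, and so $\sum_j\phi(f_j(\g))\uu_j=0$. By \eqref{eq:conj}, $\Theta_\uu$ vanishes on all $X^l\Phi^i(\ff)$ and thus on $\mathcal M$. The kernel of a matrix over $\Fq$ has the same dimension over $K$ as over $\Fq$, so (a) follows.

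If in addition $\qvan_\kappa(\g)\uu_j=\mathbf 0$ for all $j$, then $\Theta_\uu$ also vanishes on all vectors of degree less than $\kappa$. Then $\Theta_\uu=0$ and $\uu=\mathbf 0$, which proves (b).
\end{proof}

\subsection{Interpolation Step}

Let $\rr\in K^n$ be the received word, and let $\tau\ge0$ be an integer that satisfies \eqref{eq:radius2} for some $\ell\le h$. In this section, we let $\ell\ge1$ be the smallest such value. Subtracting the violated inequality for $\ell-1$ from \eqref{eq:radius2} gives
\begin{equation}\label{eq:minimal}
k-1+(\ell-1)\delta<n-\tau .
\end{equation}
For $\ell=1$, this follows directly from $2\tau<d$.

By \eqref{eq:conj}, the conjugates $\cc,\psi(\cc),\dots,\psi^{\ell-1}(\cc)$ of a codeword are the rows of a codeword of $\IGab[\ell;n,k,k+\delta,\dots,k+(\ell-1)\delta]$. The following problem is \cite[Problem~1]{WZ14} for this code. Lemma~\ref{lem:interp} is the corresponding case of \cite[Lemma~2 and Theorem~1]{WZ14}; we include the short proof.

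\begin{problem}[Interpolation Step]\label{prob:interp}
Find $Q_0,\dots,Q_\ell\in\LL$, not all zero, such that
\begin{itemize}
\item $Q_0(\g)+\sum_{i=1}^{\ell}Q_i\big(\psi^{i-1}(\rr)\big)=\mathbf 0$,
\item $\deg Q_0<n-\tau$,
\item $\deg Q_i<d-\tau-(i-1)\delta$ for $1\le i\le\ell$.
\end{itemize}
\end{problem}

\begin{lemma}[Interpolation Equation]\label{lem:interp}
Problem~\ref{prob:interp} has a solution, and in every solution $(Q_1,\dots,Q_\ell)\ne\mathbf 0$. If $\deg f<k$ and $\rk(\rr-f(\g))\le\tau$, then
\begin{equation}\label{eq:root}
Q_0+\sum_{i=1}^{\ell}Q_i\,\Phi^{i-1}(f)=0 .
\end{equation}
\end{lemma}

\begin{proof}
There are $n$ homogeneous linear equations in $n-\tau+\ell(d-\tau)-\delta\binom\ell2$ unknowns, and by \eqref{eq:radius2} this number exceeds $n$. If $Q_1=\dots=Q_\ell=0$, then $Q_0(\g)=\mathbf 0$ forces $Q_0=0$.

The left side of \eqref{eq:root} has degree less than $n-\tau$. For $\uu\in\ker(\rr-f(\g))$, its value at $\g\uu$ is $Q_0(\g\uu)+\sum_iQ_i(\psi^{i-1}(\rr\uu))=0$ by \eqref{eq:conj}. These points form a space of dimension at least $n-\tau$, so the polynomial is zero.
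\end{proof}

\subsection{Root-Finding Step}

Equation \eqref{eq:root} is a linear system over $\Fq$ in the $mk$ coordinates of $f$.

\begin{lemma}[Dimension of the Solution Space]\label{lem:dim}
The solutions of \eqref{eq:root} of degree less than $k$, if there are any, form an affine space over $\Fq$ of dimension at most $\ell-1$.
\end{lemma}

\begin{proof}
Otherwise the homogeneous equation has $\Fq$-linearly independent solutions $f_1,\dots,f_\ell$ of degree less than $k$. Then $\sum_iQ_i\Phi^{i-1}(\ff)=\mathbf 0$ is a non-trivial left relation. By \eqref{eq:minimal}, this contradicts (T2).
\end{proof}

\subsection{Pruning Step}

Testing all solutions would take up to $q^{\ell-1}$ rank computations. The next lemma avoids this.

\begin{lemma}[Pruning by Eigenvalues]\label{lem:prune}
The solutions $f$ of \eqref{eq:root} with $\deg f<k$ and $\rk(\rr-f(\g))\le\tau$ can be found in polynomial time.
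\end{lemma}

\begin{proof}
Write the solutions as $f_0+\sum_{j=1}^\nu x_jf_j$ with $\mathbf x\in\Fq^\nu$ and independent $f_1,\dots,f_\nu$. By Lemma~\ref{lem:dim}, $\nu<\ell$, and we may assume $\nu\ge1$. We use the notation of Lemma~\ref{lem:kernel}. By \eqref{eq:minimal}, $\kappa<n-\tau$. By Lemma~\ref{lem:kernel}(b), we can compute $\mathbf J_1,\dots,\mathbf J_\nu\in K^{(n-\kappa)\times m}$ such that $\mathbf J_i\C_j\B$ is the identity for $i=j$ and zero otherwise. Let $\mathbf Y$ be the matrix of $\rr-f_0(\g)$, and put $\mathbf A_i=\mathbf J_i\mathbf Y\B$.

Suppose that $\mathbf Y-\sum_jx_j\C_j$ has rank at most $\tau$. As $\tau<n-\kappa$, there is a non-zero $\uu\in K^{n-\kappa}$ with $(\mathbf Y-\sum_jx_j\C_j)\B\uu=\mathbf 0$. Multiplying by $\mathbf J_i$ gives $\mathbf A_i\uu=x_i\uu$ for all $i$.

For $i=1,\dots,\nu$, we therefore compute the tuples $(x_1,\dots,x_i)\in\Fq^i$ for which the space $\bigcap_{j\le i}\ker(\mathbf A_j-x_j\mathbf I)$ is non-zero. They are obtained by extending the tuples for $i-1$ by the eigenvalues of $\mathbf A_i$ in $\Fq$. Eigenspaces for different eigenvalues form a direct sum, so by induction on $i$ these spaces form a direct sum as well. Hence there are at most $n$ tuples at each stage. Finally, we check the rank for each tuple of length $\nu$.
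\end{proof}

\section{Construction of Twistable Evaluation Points}\label{sec:construction}

We first build a large space $V_0$ that satisfies (T1). For this space, every obstruction to (T2) comes from a commutative field $E(T)$. We then remove these obstructions by shortening the code.

The series $\Omega$ below is modelled on the generating functions for the torsion of rank-one Drinfeld modules, see \cite{Gos96}. Such torsion has been used before to obtain folding automorphisms in the Hamming metric \cite{Gur10} and rank-metric codes with locality \cite{BDM24}. No result from this theory is needed here.

\subsection{The Field}

Call $\delta\ge1$ \emph{admissible} if $q^\delta\equiv1$ modulo $12$, $15$ or $20$. Every multiple of four is admissible for every $q$. Fix $n,h\ge1$ and an admissible $\delta$. Let $(p_1,p_2)$ be $(2,3)$, $(3,5)$ or $(2,5)$, according to the modulus. Put
\[
E=\mathbb F_{q^\delta},\qquad n'=\lceil n/\delta\rceil,\qquad b=2h^2n'.
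\]
Let $b_i$ be the smallest power of $p_i$ with $b_i\ge b$, and put $m=\delta b_1b_2$. Then
\begin{equation}\label{eq:m}
4h^4\delta\lceil n/\delta\rceil^2\le m<60h^4\delta\lceil n/\delta\rceil^2 .
\end{equation}

Choose $\beta\in E$ such that $E=\Fq(\beta)$ and $\beta$ is neither a $p_1$-th nor a $p_2$-th power in $E$. Every primitive element qualifies. The primes $p_1,p_2$ divide $q^\delta-1$, and so does $4$ if $p_1=2$. By the irreducibility criterion for binomials \cite[Theorem~3.75]{LN97}, $x^{b_1b_2}-\beta$ is irreducible over $E$. Let $\theta$ be a root, so that $K=E(\theta)$.

Choose positive integers $a_1,a_2$ with $a:=a_1b_1=a_2b_2+1<b_1b_2$, and put
\[
\theta_1=\theta^{a-1},\qquad\theta_2=\theta^{a},\qquad \sigma(v)=v^{[\delta]},\qquad\psi=\sigma^a .
\]
Then $\theta_1^{b_1}=\beta^{a_2}$, $\theta_2^{b_2}=\beta^{a_1}$ and $\theta=\theta_2/\theta_1$. It follows that $\theta_i$ has degree exactly $b_i$ over $E$. The automorphism $\psi$ fixes $E(\theta_1)$ and agrees with $\sigma$ on $E(\theta_2)$.

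Let $T$ be an ordinary commuting variable, and define
\[
\Delta_{i,j}=\prod_{l=0}^{j-1}\big(1-\sigma^l(\theta_i)T\big),\qquad
\mu_i=\Delta_{i,b_i}=1-\theta_i^{b_i}T^{b_i}\in E[T],\qquad
\rho=\frac{1-\theta_1T}{1-\theta_2T}.
\]
The polynomials $\mu_1$ and $\mu_2$ are irreducible over $E$ and have different degrees, so they are coprime. Finally, put
\[
P_0=(\theta_1-\theta_2)^{-1}\big(\theta_1-\theta_2X^\delta\big)\in\LL .
\]

\subsection{A Commutative Description}

The center of $\LL$ is $\Fq[Z]$ with $Z=X^m$. Inverting its non-zero elements gives a division algebra $D$ of dimension $m^2$ over its center $\Fq(Z)$. Let $\LL'\subseteq\LL$ be the subring of polynomials in $X^\delta$. It gives in the same way a division algebra $D'\subseteq D$ of dimension $m^2/\delta$ over $\Fq(Z)$, and
\begin{equation}\label{eq:graded}
\LL=\bigoplus_{i=0}^{\delta-1}X^i\LL',\qquad D=\bigoplus_{i=0}^{\delta-1}X^iD'.
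\end{equation}

We let $\LL'$ act on $K(T)$ as follows: elements of $K$ act by multiplication, and $X^\delta*\xi=\rho\,\xi^\sigma$. This action is $E(T)$-linear, and $X^{\delta j}*1=\Delta_{1,j}/\Delta_{2,j}$. In particular, $Z$ acts as multiplication by
\[
\zeta=\mu_1^{b_2}\mu_2^{-b_1},
\]
a rational function of degree $b_1b_2$. Hence the action extends to $D'$. For $f\in D'$ we write $\widehat f=f*1$. A direct calculation gives $\widehat{P_0}=1/(1-\theta_2T)$.

\begin{lemma}[Commutative Description]\label{lem:model}
\leavevmode
\begin{itemize}
\item[(a)] The map $f\mapsto\widehat f$ is a left $K$-linear bijection $D'\to K(T)$. It maps $\{f\in\LL':\deg f\le\delta j\}$ onto $\{A/\Delta_{2,j}:A\in K[T],\ \deg A\le j\}$.
\item[(b)] There is a field embedding $\iota:E(T)\to D'$ with $\widehat{f\iota(c)}=\widehat f\,c$ for all $f\in D'$ and $c\in E(T)$.
\item[(c)] Every element of $D$ that commutes with $w=X^{-\delta a}P_0$ lies in $\iota(E(T))$.
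\end{itemize}
\end{lemma}

\begin{proof}
(a) The kernel is a proper left ideal of a division algebra, so it is zero. Both sides have dimension $m^2/\delta$ over $\Fq(Z)\cong\Fq(\zeta)$, because $[K(T):\Fq(\zeta)]=b_1b_2m$. So the map is bijective. In the second claim, the image lies in the stated space, and both spaces have dimension $j+1$ over $K$.

(b) Let $\iota(c)$ be the preimage of $c$. Then $\widehat{f\iota(c)}=f*c=(f*1)c=\widehat fc$. Taking $f=\iota(c')$ shows that $\iota$ is multiplicative. Note that $\iota(\zeta)=Z$ and that $\iota$ is the identity on $E$.

(c) Since $a=a_1b_1=a_2b_2+1$, we have
\[
\widehat{X^{\delta a}}=\frac{\mu_1^{a_1}}{\mu_2^{a_2}(1-\theta_2T)} .
\]
By (a) and (b), $w=\iota(\eta)$ with $\eta=\mu_1^{-a_1}\mu_2^{a_2}$. Now $\zeta^{a_2}\eta^{b_1}=\mu_1^{-1}$ and $\zeta^{a_1}\eta^{b_2}=\mu_2^{-1}$. So the field $\Fq(\zeta,\eta)$ contains $\beta^{a_2}T^{b_1}$ and $\beta^{a_1}T^{b_2}$, and therefore
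\[
(\beta^{a_1}T^{b_2})^{b_1}\big/(\beta^{a_2}T^{b_1})^{b_2}=\beta .
\]
It thus contains $E$, $T^{b_1}$, $T^{b_2}$ and $T$, that is, $\Fq(\zeta,\eta)=E(T)$. An element that commutes with $w$ also commutes with $Z$, and hence with all of $\iota(E(T))$. This subfield has degree $\delta b_1b_2=m$ over the center. In a central division algebra of dimension $m^2$, a subfield of degree $m$ is its own centralizer \cite[Chapter~13]{Pie82}.
\end{proof}

\subsection{A Large Evaluation Space}

Put $\Psi_i=\sum_{j=0}^{b_i-1}\Delta_{i,j}$. Its constant term $b_i$ is non-zero in $K$, and
\[
(1-\theta_iT)\Psi_i^\sigma=\Psi_i-1+\mu_i\equiv\Psi_i\pmod{T^b}.
\]
Define $\omega_0,\dots,\omega_{b-1}\in K$ by
\[
\Omega=\sum_{l=0}^{b-1}\omega_lT^l\equiv\Psi_2/\Psi_1\pmod{T^b}.
\]
Then $\Omega$ is a unit modulo $T^b$, and
\begin{equation}\label{eq:omega}
\Omega^\sigma\equiv\rho\,\Omega,\qquad\Omega^\psi\equiv\Omega/(1-\theta_2T)\pmod{T^b}.
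\end{equation}
Iterating the first congruence gives
\begin{equation}\label{eq:eval}
\sum_{l=0}^{b-1}f(\omega_l)T^l\equiv\widehat f\,\Omega\pmod{T^b}\qquad\text{for all }f\in\LL'.
\end{equation}
Let $V_0$ be the $E$-span of $\omega_0,\dots,\omega_{b-1}$. Elements of $\LL'$ act $E$-linearly on $K$.

\begin{lemma}[Properties of $V_0$]\label{lem:V0}
\leavevmode
\begin{itemize}
\item[(a)] The elements $\omega_l$ are linearly independent over $E$. Thus $V_0$ becomes an $E[T]$-module by setting $T\cdot\omega_l=\omega_{l-1}$ and $T\cdot\omega_0=0$.
\item[(b)] $\psi(v)=P_0(v)$ for all $v\in V_0$.
\item[(c)] If $F_j\in\LL$ and $c_j\in E[T]$ satisfy $\sum_jF_j\,\iota(c_j)=0$, then $\sum_jF_j(c_j\cdot v)=0$ for all $v\in V_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $j=\dim_EV_0$. The subspace polynomial $f$ of $V_0$ over the base field $E$ lies in $\LL'$ and has degree $\delta j$. By Lemma~\ref{lem:model}(a), $\widehat f=A/\Delta_{2,j}$ with $A\ne0$ and $\deg A\le j$. By \eqref{eq:eval}, $T^b$ divides $A$. Hence $j\ge b$.

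(b) By \eqref{eq:omega} and \eqref{eq:eval}, the $E$-linear maps $\psi$ and $P_0$ agree on every $\omega_l$.

(c) By \eqref{eq:graded}, it suffices to treat the case $F_j\in\LL'$. Then $\sum_j\widehat{F_j}c_j=0$, and \eqref{eq:eval} gives
\[
\sum_l\sum_jF_j(c_j\cdot\omega_l)\,T^l\equiv\sum_jc_j\widehat{F_j}\,\Omega=0\pmod{T^b}.
\]
This is the claim for $v=\omega_l$, and the general case follows by $E$-linearity.
\end{proof}

\subsection{Shortening}

Lemma~\ref{lem:mult} in the appendix provides an explicit $n$-dimensional $\Fq$-subspace $\mathcal Y\subseteq E[T]/(T^b)$ with the following property.
\begin{itemize}
\item[(Y)] Let $\nu\le h$, and let $c_1,\dots,c_\nu\in E[T]$ be linearly independent over $\Fq$ and of degree at most $hn'$. If $y_j\in\mathcal Y$ and $\sum_jc_jy_j\equiv0\pmod{T^b}$, then all $y_j$ are zero.
\end{itemize}
We pair $V_0$ with $E[T]/(T^b)$ by
\[
\Big\langle\sum_lv_l\omega_l,\ \sum_ly_lT^l\Big\rangle=\Tr_{E/\Fq}\Big(\sum_lv_ly_l\Big).
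\]
This pairing is non-degenerate, and $\langle c\cdot v,y\rangle=\langle v,cy\rangle$ for $c\in E[T]$. Let $W=\mathcal Y^\perp\subseteq V_0$, and let $G$ be the subspace polynomial of $W$, so that $\deg G=\delta b-n$. The space $V=G(V_0)\cong V_0/W$ has dimension $n$ over $\Fq$. Our evaluation points are an arbitrary basis $\g$ of $V$.

\begin{theorem}[Explicit Twistable Evaluation Points]\label{thm:construction}
For all $q$, all $n,h\ge1$ and every admissible $\delta$, the vector $\g\in\Fqm^n$ is $(h,\delta)$-twistable, where $m$ satisfies \eqref{eq:m}. The field $\Fqm$ and the data $\g,\psi,P$ can be computed in polynomial time.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:V0}(b), $G^\psi P_0(v)=\psi(G(v))$ for $v\in V_0$. So $G^\psi P_0$ vanishes on $W$, and $G^\psi P_0=PG$ for some $P\in\LL$ of degree $\delta$. Then $\psi(G(v))=P(G(v))$ for $v\in V_0$, which is (T1). We also obtain
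\begin{equation}\label{eq:Phi}
\Phi(f)\,G=(fG)^\psi P_0=X^{\delta a}\,(fG)\,w\qquad\text{for all }f\in\LL .
\end{equation}

Suppose that (T2) fails, and take a counterexample $f_1,\dots,f_\nu$ with minimal $\nu$. Clearly $\nu\ge2$. Put $\mathbf x_i=\Phi^i(\ff)G\in\LL^\nu$. Left independence over $\LL$ and over $D$ are equivalent, since central denominators can be cleared. We reach a contradiction in three steps.

\emph{Step 1: A relation with coefficients in $E[T]$.}
By minimality, $\mathbf x_0,\dots,\mathbf x_{\nu-2}$ remain independent after their last entry is deleted. Hence their left $D$-span $\mathcal S$ has a basis of the form
\[
\boldsymbol\epsilon_j-\gamma_j\boldsymbol\epsilon_\nu\qquad(1\le j<\nu),
\]
where $\gamma_j\in D$ and the $\boldsymbol\epsilon_j$ are the unit vectors. With $\gamma_\nu=1$, this means $\mathcal S=\{\mathbf x\in D^\nu:\sum_jx_j\gamma_j=0\}$.

By assumption, $\mathbf x_{\nu-1}\in\mathcal S$. By \eqref{eq:Phi}, $\mathbf x_iw=X^{-\delta a}\mathbf x_{i+1}$, and so $\mathcal Sw\subseteq\mathcal S$. Applying this to the above basis gives $w\gamma_j=\gamma_jw$. By Lemma~\ref{lem:model}(c), all $\gamma_j$ lie in $\iota(E(T))$. After multiplying them on the right by a common factor, we obtain $c_1,\dots,c_\nu\in E[T]$ with greatest common divisor $1$ such that
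\begin{equation}\label{eq:relation}
\sum_jx_j\,\iota(c_j)=0\qquad\text{for all }\mathbf x\in\mathcal S .
\end{equation}

\emph{Step 2: The degree $H=\max_j\deg c_j$ is at most $hn'$.}
Let $N$ be a large integer, and let $\mathcal P$ be the set of elements of $\LL G$ of degree less than $\delta N$. It is a left $K$-space of dimension $\delta(N-b)+n$. We estimate the rank of the left $K$-linear map
\[
\Sigma:\mathcal P^\nu\to D,\qquad\mathbf x\mapsto\sum_jx_j\,\iota(c_j).
\]

We have $\deg\Phi^i(f_j)<n$ for $i<\nu$, and so $\deg\mathbf x_i<\delta b$. Hence all vectors $\sum_{i=0}^{\nu-2}u_i\mathbf x_i$ with $u_i\in\LL$ and $\deg u_i<\delta(N-b)$ lie in $\mathcal P^\nu$. By \eqref{eq:relation} they lie in the kernel of $\Sigma$, and they form a space of dimension $(\nu-1)\delta(N-b)$. Therefore
\begin{equation}\label{eq:upper}
\dim_K\Sigma(\mathcal P^\nu)\le\delta(N-b)+\nu n .
\end{equation}

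For a lower bound, let $A\in K[T]$ with $\deg A<N-b$. By Lemma~\ref{lem:model}(a), there is $u\in\LL'$ with $\deg u\le\delta(N-1)$ and $\widehat u=T^bA/\Delta_{2,N-1}$. By \eqref{eq:eval}, $u$ vanishes on $V_0$, and in particular on $W$. So $X^iu\in\mathcal P$ for $0\le i<\delta$.

For large $N$, the sums $\sum_jA_jc_j$ with $\deg A_j<N-b$ are exactly the polynomials of degree less than $N-b+H$. Indeed, B\'ezout's identity gives all polynomials of degree less than $H$, and division by a $c_j$ of degree $H$ gives the rest. By Lemma~\ref{lem:model}(b), there is thus a left $K$-space $\mathcal U\subseteq D'$ of dimension $N-b+H$ such that the image of $\Sigma$ contains $X^i\mathcal U$ for $0\le i<\delta$. By \eqref{eq:graded}, the sum of these spaces is direct, so the image has dimension at least $\delta(N-b+H)$. Comparison with \eqref{eq:upper} gives $H\le\nu n/\delta\le hn'$.

\emph{Step 3: The relation is impossible.}
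For $\mathbf x=\mathbf x_0$, equation \eqref{eq:relation} reads $\sum_jf_jG\,\iota(c_j)=0$. Express the $c_j$ in a basis $c'_1,\dots,c'_{\nu'}$ of their $\Fq$-span. This gives $\sum_lf'_lG\,\iota(c'_l)=0$, where each $f'_l$ is a non-trivial $\Fq$-linear combination of the $f_j$. In particular, $f'_l\ne0$ and $\deg f'_l<n$. By Lemma~\ref{lem:V0}(c),
\begin{equation}\label{eq:final}
\sum_lf'_l\big(G(c'_l\cdot v)\big)=0\qquad\text{for all }v\in V_0 .
\end{equation}
The dual space of $V_0/W$ is $\mathcal Y$. Hence the transpose of the map
\[
V_0\to(V_0/W)^{\nu'},\qquad v\mapsto(c'_l\cdot v+W)_l,
\]
is $(y_l)_l\mapsto\sum_lc'_ly_l$. By Step~2 and (Y), the transpose is injective, so the map itself is surjective. Thus the arguments $G(c'_l\cdot v)$ in \eqref{eq:final} run through all of $V^{\nu'}$, and $f'_1$ vanishes on $V$. This contradicts $f'_1\neq0$ and $\deg f'_1<n$, and (T2) is proved.

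Finally, Shoup's algorithms \cite{Sho90,Sho92} construct $E$, together with a subset of $E$ that contains a primitive element, in deterministic time polynomial in $p$ and $\log|E|$. We find $\beta$ by testing the elements of this subset. All other steps use only polynomial arithmetic and linear algebra.
\end{proof}

\section{Decoding Approaches}\label{sec:decoding}

We now return to an arbitrary interleaving order $s$.

\subsection{A List Decoding Approach}

The proof of the next lemma adapts the partition argument of Chen and Zhang \cite{CZ25} for folded Reed--Solomon codes from sets of positions to subspaces.

\begin{lemma}[Maximum List Size]\label{lem:listsize}
Let $\g$ be $(h,\delta)$-twistable and let $\ell\le h$. For every $\rr\in K^{s\times n}$ and all distinct codewords $\cc_0,\dots,\cc_\ell$ of $\IGab[s;n,k^{(1)},\dots,k^{(s)}]$,
\begin{equation}\label{eq:average}
\sum_{j=0}^{\ell}\rk(\rr-\cc_j)\ge\ell d-\delta\binom\ell2 .
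\end{equation}
\end{lemma}

\begin{proof}
For $i\ne j$, the vectors $\boldsymbol\lambda\in K^s$ with $\boldsymbol\lambda\cc_i=\boldsymbol\lambda\cc_j$ form a proper subspace. Since $\binom{\ell+1}2<2^\ell\le q^m$, some $\boldsymbol\lambda$ avoids all these subspaces. The words $\boldsymbol\lambda\cc_j$ are distinct codewords of $\Gab[n,k]$, and multiplication by $\boldsymbol\lambda$ does not increase the rank. So we may assume $s=1$.

For a codeword $\cc$, put $U_\cc=\ker(\rr-\cc)$. For a non-empty set $\mathcal J$ of at most $h+1$ codewords, put
\[
\chi(\mathcal J)=\sum_{\cc\in\mathcal J}\dim U_\cc-\dim\sum_{\cc\in\mathcal J}U_\cc .
\]
Let $\varphi(x)=x(k-1)+\delta\binom x2$. We show by induction that $\chi(\mathcal J)\le\varphi(|\mathcal J|-1)$. For $\mathcal J=\{\cc_0,\dots,\cc_\ell\}$ this gives $\sum_j\dim U_{\cc_j}\le n+\varphi(\ell)$, which is \eqref{eq:average}.

The case $|\mathcal J|=1$ is trivial. Otherwise fix $\cc_*\in\mathcal J$. Among the differences $\cc-\cc_*$ with $\cc\in\mathcal J$, choose a basis $f_1(\g),\dots,f_\nu(\g)$ of their $\Fq$-span, and write
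\[
\cc-\cc_*=\sum_{i=1}^\nu x_i(\cc)f_i(\g).
\]
Let $\mathcal J_0=\{\cc_*\}$. For $1\le i\le\nu$, let $\mathcal J_i$ consist of those $\cc$ whose last non-zero coordinate is $x_i(\cc)$. This partitions $\mathcal J$ into $\nu+1\ge2$ non-empty parts. Choose subspaces $U'_\cc\subseteq U_\cc$ such that $\sum_{\cc\in\mathcal J_i}U_\cc=\bigoplus_{\cc\in\mathcal J_i}U'_\cc$ for every $i$. The space
\[
\mathcal Z=\Big\{(\uu_\cc)\in\prod_{\cc\in\mathcal J}U'_\cc\ :\ \sum_\cc\uu_\cc=\mathbf 0\Big\}
\]
has dimension $\chi(\mathcal J)-\sum_i\chi(\mathcal J_i)$.

Map $(\uu_\cc)\in\mathcal Z$ to $(\mathbf v_1,\dots,\mathbf v_\nu)$, where $\mathbf v_i=\sum_\cc x_i(\cc)\uu_\cc$. Since $\cc\,\uu_\cc=\rr\,\uu_\cc$,
\[
\sum_if_i(\g)\mathbf v_i=\sum_\cc(\cc-\cc_*)\uu_\cc=(\rr-\cc_*)\sum_\cc\uu_\cc=0 .
\]
So the image lies in the kernel considered in Lemma~\ref{lem:kernel}(a). The map is also injective. For a non-zero element of $\mathcal Z$, let $i$ be the largest index such that $\uu_\cc\ne\mathbf 0$ for some $\cc\in\mathcal J_i$. Then $i\ge1$ because $|\mathcal J_0|=1$, and $\mathbf v_i=\sum_{\cc\in\mathcal J_i}x_i(\cc)\uu_\cc\ne\mathbf 0$ because the sum is direct.

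Hence $\dim\mathcal Z\le\varphi(\nu)$. By induction and the superadditivity of $\varphi$,
\[
\chi(\mathcal J)\le\varphi(\nu)+\sum_{i=0}^\nu\varphi(|\mathcal J_i|-1)\le\varphi(|\mathcal J|-1).\qedhere
\]
\end{proof}

The following algorithm collects the decoding steps, and Theorem~\ref{thm:list} is our main result.

\begin{algo}[List Decoding]\label{alg:list}
\emph{Input:} the rows $\rr^{(1)},\dots,\rr^{(s)}$ of $\rr$ and the radius $\tau$.

Let $\mathcal L_0$ contain only the empty matrix. For $i=1,\dots,s$:
\begin{enumerate}
\item \textbf{Interpolation step:} solve Problem~\ref{prob:interp} for $\rr^{(i)}$.
\item \textbf{Root-finding step:} solve \eqref{eq:root} over $\Fq$.
\item \textbf{Pruning step:} use Lemma~\ref{lem:prune} to find all $f$ with $\deg f<k^{(i)}$ and $\rk(\rr^{(i)}-f(\g))\le\tau$.
\item Append each of these words $f(\g)$ as a new row to each matrix in $\mathcal L_{i-1}$. Let $\mathcal L_i$ consist of the results within distance $\tau$ of the first $i$ rows of $\rr$.
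\end{enumerate}
\emph{Output:} $\mathcal L_s$.
\end{algo}

\begin{theorem}[List Decoding of Interleaved Gabidulin Codes]\label{thm:list}
Let $q$ be a prime power, let $n,h\ge1$, and let $\delta$ be admissible, for example a multiple of four. In polynomial time one can construct $m<60h^4\delta\lceil n/\delta\rceil^2$ and evaluation points $\g\in\Fqm^n$ with the following property. Consider any code $\IGab[s;n,k^{(1)},\dots,k^{(s)}]$ with these points, let $k=\max_ik^{(i)}$ and $1\le\ell\le h$, and let the integer $\tau\ge0$ satisfy
\[
\tau<\frac{\ell}{\ell+1}\Big(n-k+1-\frac{\ell-1}2\,\delta\Big).
\]
Then there are at most $\ell$ codewords within rank distance $\tau$ of any received word, and Algorithm~\ref{alg:list} returns exactly these codewords in polynomial time. The same conclusion holds for every $(h,\delta)$-twistable vector with known $\psi$ and $P$.
\end{theorem}

\begin{proof}
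Take $\g$ from Theorem~\ref{thm:construction}. By \eqref{eq:radius2} and Lemma~\ref{lem:listsize}, a ball of radius $\tau$ cannot contain $\ell+1$ codewords. This also holds for the codes formed by any subset of the rows. By Lemmas~\ref{lem:interp}--\ref{lem:prune}, Steps 1--3 run in polynomial time and find all codewords within distance $\tau$ of the $i$-th row. Deleting rows does not increase the rank. By induction, $\mathcal L_i$ is therefore the complete list for the first $i$ rows. In particular, $|\mathcal L_i|\le\ell$, so Step~4 tests at most $\ell^2$ matrices.
\end{proof}

\begin{corollary}[Choices of Parameters]\label{cor:params}
There are explicit evaluation points for which the following radii are decoded in polynomial time, for all $s$ and all $k$.
\begin{itemize}
\item[(a)] For every $q$, $0<\varepsilon<1$ and $n\ge8/\varepsilon^2$: radius $n-k-\varepsilon n$, with list size $\lceil2/\varepsilon\rceil$ and $m=O(n/\varepsilon^6)$.
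\item[(b)] For every $q$ and $\ell$: radius $\frac{\ell}{\ell+1}(n-k)-2\ell$, with list size $\ell$ and $m=O(\ell^4n^2)$.
\item[(c)] For every $q$: radius $n-k-3\sqrt n$, with list size $\lceil\sqrt n\,\rceil$ and $m=O(n^4)$.
\item[(d)] For $q\equiv1$ modulo $12$, $15$ or $20$: the generalized Singleton radius $\frac23(n-k)$, with list size two and $m<960n^2$.
\end{itemize}
\end{corollary}

\begin{proof}
Take $h=\ell$. The right side of \eqref{eq:radius} is at least $d-\frac{\ell-1}2\delta-\frac n{\ell+1}$. For (a), take $\ell=\lceil2/\varepsilon\rceil$ and $\delta=4\lfloor\varepsilon^2n/8\rfloor$. Then $\varepsilon^2n/4\le\delta\le\varepsilon^2n/2$, and both subtracted terms are less than $\varepsilon n/2$. For (b) and (c), take $\delta=4$, with $\ell=\lceil\sqrt n\,\rceil$ in (c). For (d), take $\delta=1$ and $\ell=2$; then \eqref{eq:radius2} reads $3\tau\le2(n-k)$.
\end{proof}

\begin{example}[Decoding Radii]
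Let $q=2$, $n=100$, $s=2$ and $k^{(1)}=k^{(2)}=20$. A bounded minimum distance decoder corrects $40$ errors. The decoder of \cite{WZ14} reaches $\tau=53$, with the bound $2^{20m}$ on the list size. With $\delta=4$ and $h=\ell=6$, Theorem~\ref{thm:list} gives $\tau=60$ with at most six codewords. Here $m=4\cdot3^7\cdot5^5$, so our constants are far from practical.
\end{example}

For fixed $h\ge2$, a rate bounded away from $0$ and $1$, and $\delta\le(n-k)/2$, the order $n^2/\delta$ of our extension degree is optimal for the guarantee \eqref{eq:average}. This follows from the next lemma, whose pigeonhole argument goes back to \cite{AGL24} and, in the rank metric, to \cite{GXYZ24}.

\begin{lemma}[Lower Bound on the Extension Degree]
If a code $\Gab[n,k]$ with arbitrary evaluation points satisfies \eqref{eq:average} for $\ell=2$, then $m\ge(k-1)(n-k-\delta)/(\delta+1)$.
\end{lemma}

\begin{proof}
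Suppose not; then $k\ge2$ and $n-k-\delta\ge1$. Write the span of $\g$ as $I\oplus I'$ with $\dim I=\delta+1$. The space $I'$ has at least $q^{(k-1)(n-k-\delta)}>q^{m(\delta+1)}$ subspaces of dimension $k-1$. So two of their subspace polynomials, $f\neq f'$, agree on $I$. Let $\rr$ be the evaluation at $\g$ of the $\Fq$-linear map that equals $f$ on $I$ and zero on $I'$. Its distance from the zero codeword is at most $\delta+1$, and its distances from $f(\g)$ and $f'(\g)$ are at most $d-\delta-1$. The sum is less than $2d-\delta$, contrary to \eqref{eq:average}.
\end{proof}

\subsection{A Probabilistic Unique Decoding Approach}

We obtain a unique decoder by declaring a failure unless the list has exactly one element. Since the list is computed exactly, a standard union bound controls the failure probability, and no assumption on the distribution of the interpolation polynomials is needed.

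\begin{theorem}[Unique Decoding of Interleaved Gabidulin Codes]
In the setting of Theorem~\ref{thm:list}, let the error be uniformly distributed over the matrices in $K^{s\times n}$ of a given rank $t\le\tau$. Then Algorithm~\ref{alg:list} returns the transmitted codeword and no other, except with probability at most
\[
16\,q^{\tau(n-\tau)-sm(n-k-\tau)} .
\]
For the parameters of Corollary~\ref{cor:params}(a), this is at most $q^{-sn^2}$.
\end{theorem}

\begin{proof}
Condition on the kernel $U$ of the error $\ee$. A failure means that $\ee$ agrees with a non-zero codeword on some subspace $U'\subseteq\Fq^n$ of dimension $n-\tau$. There are fewer than $4q^{\tau(n-\tau)}$ such subspaces. Fix one, and let $j=\dim(U\cap U')$. The codeword vanishes on $U\cap U'$, so $j<k$ and there are at most $q^{sm(k-j)}$ choices for it. The error induces a uniformly distributed injective map $U'/(U\cap U')\to\Fq^{sm}$, and there are more than $q^{sm(n-\tau-j)}/4$ such maps. Hence $U'$ causes a failure with probability at most $4q^{-sm(n-k-\tau)}$.

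In Corollary~\ref{cor:params}(a), we have $n-k-\tau\ge\varepsilon n$, and $m\ge128n/\varepsilon^6$ by \eqref{eq:m}. This gives the last claim.
\end{proof}

\section{Error-Erasure Decoding}\label{sec:erasures}

We use the erasure model of \cite[Section~5]{WZ14}, which builds on \cite{SKK08}, but we do not need $n=m$. The $i$-th row of the error has the form
\begin{equation}\label{eq:erasure}
\ee^{(i)}=\mathbf a^{(i,R)}\B^{(i,R)}+\mathbf a^{(i,C)}\B^{(C)}+\mathbf a^{(i,E)}\B^{(E)}.
\end{equation}
The three row vectors have entries in $K$ and lengths $\varrho^{(i)}$, $\gamma$ and $t$. The three matrices have entries in $\Fq$, and $\B^{(C)}$ has rank $\gamma$. The receiver knows $\B^{(C)}$ and all $\mathbf a^{(i,R)}$.

\begin{theorem}[List Decoding of Errors and Erasures]
Let $\g$ be as in Theorem~\ref{thm:list}. Let $k'=\max_i(k^{(i)}+\varrho^{(i)})$, let $1\le\ell\le h$, and let the integer $\tau\ge0$ satisfy
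\[
\tau<\frac{\ell}{\ell+1}\Big(n-\gamma-k'+1-\frac{\ell-1}2\,\delta\Big).
\]
In polynomial time one can compute a list of at most $\ell$ codewords that contains every codeword whose difference from the received word has the form \eqref{eq:erasure} with $t\le\tau$.
\end{theorem}

\begin{proof}
Let the columns of $\mathbf N\in\Fq^{n\times(n-\gamma)}$ be a basis of the right kernel of $\B^{(C)}$. The vector $\g'=\g\mathbf N$ is $(h,\delta)$-twistable with the same $\psi$ and $P$, because (T1) is $\Fq$-linear and (T2) becomes weaker when $n$ decreases. Let $\Lambda^{(i)}$ be the subspace polynomial of the span of the entries of $\mathbf a^{(i,R)}$. If $\rr^{(i)}=f^{(i)}(\g)+\ee^{(i)}$, then
\[
\Lambda^{(i)}\big(\rr^{(i)}\mathbf N\big)=\big(\Lambda^{(i)}f^{(i)}\big)(\g')+\Lambda^{(i)}\big(\mathbf a^{(i,E)}\big)\B^{(E)}\mathbf N .
\]
The first terms form a codeword of $\IGab[s;n-\gamma,k',\dots,k']$ with evaluation points $\g'$. The second terms form a matrix of rank at most $t$. We apply Algorithm~\ref{alg:list} to this code and divide the $i$-th polynomial of each result by $\Lambda^{(i)}$ on the left. Results with a non-zero remainder, or with a quotient of degree at least $k^{(i)}$, are discarded.
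\end{proof}

\section{Conclusion and Outlook}\label{sec:conclusion}

We have constructed evaluation points, over every base field, for which Gabidulin codes and all their interleavings are list decodable up to capacity in polynomial time, with a list size independent of $n$, $q$ and $s$. The same points support unique decoding of random errors and decoding with row and column erasures.

Three questions remain open. First, one would like explicit codes that meet the generalized Singleton bound exactly for every list size. We prove this only in the case of Corollary~\ref{cor:params}(d); in general we lose at most $2\ell$ in the radius. This loss cannot be removed just by improving the bound in Lemma~\ref{lem:kernel}(a): for any $\g$, with $k=1$ and $f_j=g_{j-1}$, the identities $g_ig_j=g_jg_i$ already give a kernel of dimension $\binom\nu2$. Second, our extension degree $O(n/\varepsilon^6)$ is larger than the degree $O(n/\varepsilon^2)$ that suffices for the non-algorithmic result of \cite{YZ26}. Third, our decoder relies on (T1), so it does not apply to uniformly random evaluation points.

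\section*{Appendix}

We use the notation of Section~\ref{sec:construction} and put $M=2hn'$, so that $b=hM$. For $z\in E[T]$ and an integer $i$, let $z^{\langle i\rangle}$ be obtained by applying $\alpha\mapsto\alpha^{[i]}$ to the coefficients. Fix any $n$-dimensional $\Fq$-subspace $\mathcal Y_0$ of the polynomials in $E[T]$ of degree less than $n'$, and define
\[
y(z)=\sum_{i=1}^{h}T^{(i-1)M}\,z^{\langle i\rangle}(T^i),\qquad\mathcal Y=\{y(z):z\in\mathcal Y_0\}.
\]

\begin{lemma}[Multiplication Without Loss]\label{lem:mult}
The $\Fq$-space $\mathcal Y\subseteq E[T]/(T^b)$ has dimension $n$ and satisfies \textup{(Y)}.
\end{lemma}

\begin{proof}
The map $z\mapsto y(z)$ is $\Fq$-linear, and the first $M$ coefficients of $y(z)$ determine $z$. Hence $\dim\mathcal Y=n$.

Let $c_1,\dots,c_\nu$ be as in (Y), and suppose that $\sum_jc_j\,y(z_j)\equiv0\pmod{T^b}$. Every product $c_j(T)z_j^{\langle i\rangle}(T^i)$ has degree at most $hn'+h(n'-1)<M$. So the $h$ blocks do not overlap, and
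\[
\sum_jc_j(T)\,z_j^{\langle i\rangle}(T^i)=0\qquad(1\le i\le h).
\]
Put $\alpha_i=h!/i$. Substituting $T^{\alpha_i}$ for $T$ and undoing the Frobenius power on the coefficients gives
\[
\sum_jc_j^{\langle-i\rangle}(T^{\alpha_i})\,z_j(T^{h!})=0\qquad(1\le i\le h).
\]
It therefore suffices to show that $\det\big(c_j^{\langle-i\rangle}(T^{\alpha_i})\big)_{1\le i,j\le\nu}\ne0$.

Replacing the $c_j$ by another basis of their $\Fq$-span multiplies this determinant by a non-zero constant. We may thus assume that $\deg c_1\ge\dots\ge\deg c_\nu$, and that the leading coefficients $\lambda_j$ of the polynomials of any one degree are linearly independent over $\Fq$. The term of the determinant that belongs to a permutation $\pi$ has degree $\sum_i\alpha_i\deg c_{\pi(i)}$. The $\alpha_i$ are strictly decreasing. By the rearrangement inequality, this degree is maximal exactly when $\deg c_{\pi(i)}=\deg c_i$ for all $i$.

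Consequently, the coefficient of the maximal degree is the product of the determinants $\det(\lambda_j^{[-i]})_{i,j\in I}$, where $I$ runs through the maximal intervals on which $\deg c_j$ is constant. Up to the order of the rows and a Frobenius power, each of these matrices is a square $q$-Vandermonde matrix of linearly independent elements. So the product is non-zero.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AGL24} O.~Alrabiah, V.~Guruswami, R.~Li: AG codes have no list-decoding friends: approaching the generalized Singleton bound requires exponential alphabets. SODA 2024.

\bibitem{BJPR21} H.~Bartz, T.~Jerkovits, S.~Puchinger, J.~Rosenkilde: Fast decoding of codes in the rank, subspace, and sum-rank metric. IEEE Trans. Inf. Theory 67 (2021).

\bibitem{BDM24} L.~Bastioni, M.~O.~Darwish, G.~Micheli: Optimal rank-metric codes with rank-locality from Drinfeld modules. arXiv:2407.06081.

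\bibitem{Ber70} E.~R.~Berlekamp: Factoring polynomials over large finite fields. Math. Comp. 24 (1970).

\bibitem{CZ25} Y.~Chen, Z.~Zhang: Explicit folded Reed--Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. STOC 2025.

\bibitem{Del78} P.~Delsarte: Bilinear forms over a finite field, with applications to coding theory. J. Combin. Theory Ser. A 25 (1978).

\bibitem{Gab85} E.~M.~Gabidulin: Theory of codes with maximum rank distance. Probl. Inf. Transm. 21 (1985).

\bibitem{Gos96} D.~Goss: Basic Structures of Function Field Arithmetic. Springer, 1996.

\bibitem{GXYZ24} Z.~Guo, C.~Xing, C.~Yuan, Z.~Zhang: Random Gabidulin codes achieve list decoding capacity in the rank metric. FOCS 2024; arXiv:2404.13230, with an erratum of July 2026.

\bibitem{GXYZ25} Z.~Guo, C.~Xing, C.~Yuan, Z.~Zhang: Gabidulin codes achieve list decoding capacity with an order-optimal column-to-row ratio. APPROX/RANDOM 2025.

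\bibitem{Gur10} V.~Guruswami: Cyclotomic function fields, Artin--Frobenius automorphisms, and list error correction with optimal rate. Algebra Number Theory 4 (2010).

\bibitem{GK16} V.~Guruswami, S.~Kopparty: Explicit subspace designs. Combinatorica 36 (2016).

\bibitem{GWX16} V.~Guruswami, C.~Wang, C.~Xing: Explicit list-decodable rank-metric and subspace codes via subspace designs. IEEE Trans. Inf. Theory 62 (2016).

\bibitem{GX13} V.~Guruswami, C.~Xing: List decoding Reed--Solomon, algebraic-geometric, and Gabidulin subcodes up to the Singleton bound. STOC 2013.

\bibitem{LN97} R.~Lidl, H.~Niederreiter: Finite Fields, 2nd edition. Cambridge University Press, 1997.

\bibitem{LO06} P.~Loidreau, R.~Overbeck: Decoding rank errors beyond the error correcting capability. ACCT 2006.

\bibitem{Pie82} R.~S.~Pierce: Associative Algebras. Springer, 1982.

\bibitem{RW16} N.~Raviv, A.~Wachter-Zeh: Some Gabidulin codes cannot be list decoded efficiently at any radius. IEEE Trans. Inf. Theory 62 (2016); correction in 63 (2017).

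\bibitem{Rot91} R.~M.~Roth: Maximum-rank array codes and their application to crisscross error correction. IEEE Trans. Inf. Theory 37 (1991).

\bibitem{SSB10} G.~Schmidt, V.~Sidorenko, M.~Bossert: Syndrome decoding of Reed--Solomon codes beyond half the minimum distance based on shift-register synthesis. IEEE Trans. Inf. Theory 56 (2010).

\bibitem{ST20} C.~Shangguan, I.~Tamo: Combinatorial list-decoding of Reed--Solomon codes beyond the Johnson radius. STOC 2020.

\bibitem{Sho90} V.~Shoup: New algorithms for finding irreducible polynomials over finite fields. Math. Comp. 54 (1990).

\bibitem{Sho92} V.~Shoup: Searching for primitive roots in finite fields. Math. Comp. 58 (1992).

\bibitem{SB10} V.~Sidorenko, M.~Bossert: Decoding interleaved Gabidulin codes and multisequence linearized shift-register synthesis. ISIT 2010.

\bibitem{SKK08} D.~Silva, F.~R.~Kschischang, R.~K\"otter: A rank-metric approach to error control in random network coding. IEEE Trans. Inf. Theory 54 (2008).

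\bibitem{WZ14} A.~Wachter-Zeh, A.~Zeh: List and unique error-erasure decoding of interleaved Gabidulin codes with interpolation techniques. Des. Codes Cryptogr. 73 (2014); arXiv:1404.6048.

\bibitem{YZ26} C.~Yuan, R.~Zhu: Random Gabidulin codes achieve list decoding capacity over arbitrary base fields. arXiv:2612.01276.

\end{thebibliography}

\end{document}
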